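# Maintaining an Exact Maximum Matching in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give the first fully dynamic algorithm that maintains the edges of an exact maximum matching in truly subquadratic time per update. It works in general graphs and against an adaptive adversary. Its worst-case update time is $\tilde O(\mu^{1.804})$, where $\mu\le n/2$ is the current size of the matching. Previous subquadratic algorithms maintained only the size or the vertex set of a maximum matching, even in bipartite graphs.

## 1. Introduction

Let $G$ be a graph with $n$ vertices, $m$ edges and matching number $\mu$, subject to edge insertions and deletions. One augmenting-path search restores a maximum matching after each update [10, 11]. On dense graphs this takes quadratic time. So does recomputation with the recent almost-optimal static algorithms [15, 18].

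**Previous results.** Sankowski [21] showed in 2007 that the *number* $\mu$ can be maintained in subquadratic time. Van den Brand, Nanongkai and Saranurak [6] improved the bound to $O(n^{1.407})$. Van den Brand, Kumar and Zhang [5] recently showed how to maintain:

- the number $\mu$, in time $\tilde O(\mu^{1.405})$;
- the vertex set of a maximum matching, in time $\tilde O(n^{1.405})$;
- a maximum matching of a bipartite graph, in time $O(\mu^2)$.

These exponents use the matrix multiplication bounds available to the respective authors. Maintaining the matching itself in subquadratic time is stated as an open problem in [5].

Choudhary, Kumar and Saggi [8] give sensitivity oracles for the existence of a perfect matching. Reporting a path in a dynamic digraph is possible in subquadratic time [3, 14]. This does not solve the matching problem, because one augmentation can reverse $\Omega(n)$ arcs of the residual graph. Fast matrix multiplication is expected to be necessary for any truly subquadratic bound [1].

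**New results.** Fix $\omega\in[9/4,5/2]$ such that $n\times n$ matrices over $\mathbb F_3$ can be multiplied in $O(n^\omega)$ operations, and put
$$\gamma=\frac{\omega^2+\omega-1}{2\omega-1}<2 .$$

**Theorem 1.** *There is a Monte Carlo algorithm that explicitly maintains a maximum matching of a general graph under edge insertions and deletions in worst-case time $\tilde O((\mu+1)^\gamma)$ per update. Preprocessing takes time $\tilde O(n+m+\mu^\omega)$. Over polynomially many updates, all the matchings are maximum with high probability, even if the adversary sees every earlier matching.*

The bound of [2] on matrix multiplication gives $\gamma<1.869$. The recent bound $9/4$ [19], which holds over every field [9], gives $\gamma=101/56+\varepsilon<1.804$. We do not claim that this exponent is optimal.

The core of the proof is a static data structure. Call a graph *matchable* if it has a perfect matching. An edge is *inside* a set $U$ if both its ends lie in $U$. A graph $G'$ is a *$k$-variant* of $G$ if it has the same vertices and differs from $G$ only inside a set $U$ of at most $k$ vertices. It is specified by $U$ and $G'[U]$.

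**Theorem 2.** *Let $G$ be a matchable $n$-vertex graph, and let $1\le q\le k$ with $kq\le n$. After preprocessing in time $\tilde O(n^\omega+qn^2)$, the following query can be answered with high probability in time*
$$\tilde O\big(n^2/q+n(kq)^{\omega-1}\big).$$
*Given a $k$-variant $G'$ of $G$, either report that $G'$ is not matchable, or list a set of edges of $G'$ that contains a perfect matching.*

The list has subquadratic length, so we can afford to search it for an augmenting path.

**Overview.** The proof has three parts.

1. Linear algebra quickly finds the vertices that some perfect matching covers with edges of a prescribed class, provided there are few such vertices (Section 3).
2. We repeatedly choose a random edge that lies in a perfect matching and remove its ends. After $\tilde O(kq)$ removals, all but $O(n^2/q)$ of the edges that still lie in perfect matchings can be discarded, simultaneously for all $k$-variants (Section 4).
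3. The edges that no longer lie in perfect matchings may be numerous, and a variant may need them. However, we can order the vertices so that every near-perfect matching crosses every prefix cut few times (Section 5). This lets us apply part 1 recursively (Section 6).

Section 7 deduces Theorem 1.

## 2. Preliminaries

We write $J-S$ for deletion of vertices, $J\setminus R$ for deletion of edges, and $\Gamma$ for neighbourhoods. Logarithmic factors and failure probabilities are always measured in terms of the original graph, even when a statement is applied to a smaller one.

Let $J$ be matchable. A pair $xy$ of distinct vertices is *allowed* if $J-x-y$ is matchable, and *forbidden* otherwise. Thus an edge is allowed exactly when it lies in a perfect matching.

The Tutte matrix $T$ of $J$ is the skew-symmetric matrix with one indeterminate for each edge. It is nonsingular exactly when $J$ is matchable. In that case $(T^{-1})_{xy}\ne0$ exactly when $xy$ is allowed [20].

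Our algorithms substitute random elements of a polynomially large extension of $\mathbb F_3$ for the indeterminates. By the Schwartz–Zippel lemma, one inversion then finds all allowed pairs with high probability. A maximum matching can also be found in time $\tilde O(n^\omega)$ [12, 17], and an augmenting path in near-linear time [10, 11].

For a matching $N$, an *$N$-link* is an $N$-alternating path whose first and last edges belong to $N$. A single edge of $N$ is a link.

**Lemma 3.** *Let $J$ be matchable and $X,Y\subseteq V(J)$. Suppose that $xy$ is forbidden for all distinct $x\in X$ and $y\in Y$. If a matching $N$ of $J$ misses $d$ vertices, then there are at most $d$ vertex-disjoint $N$-links from $X$ to $Y$.*

*Proof.* Work with the symbolic Tutte matrix $T$ and its inverse $A$. Let $W=V(N)$, and let $\bar W$ be its complement. The matrix $T[W,W]$ is nonsingular, and $TA=I$ gives
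$$T[W,W]^{-1}=A[W,W]+T[W,W]^{-1}\,T[W,\bar W]\,A[\bar W,W].$$
The last term has rank at most $d$.

Take $p$ disjoint links, the $i$th from $x_i\in X$ to $y_i\in Y$. Let $C$ be the submatrix of $T[W,W]^{-1}$ with rows $x_i$ and columns $y_j$. Since every $A_{x_iy_j}$ is zero, $C$ has rank at most $d$.

Now set to zero all indeterminates outside $N$ and the links. The resulting graph on $W$ is a disjoint union of the links and single edges. It is matchable, and $x_iy_j$ is allowed in it exactly when $i=j$. So $C$ specializes to a nonsingular diagonal matrix, and $p\le d$. ∎

## 3. An output-sensitive algebraic primitive

Given a matchable graph and a list of its edges, define the *greedy matching* $Q$ as follows. Start with $Q=\emptyset$ and scan the list. Accept an edge $e$ if it is disjoint from $V(Q)$ and $Q+e$ extends to a perfect matching.

The next lemma uses the lazy elimination technique of Mucha and Sankowski [17] and Harvey [12].

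**Lemma 4.** *A matchable $n$-vertex graph $J$ can be preprocessed in time $\tilde O(n^\omega)$ for the following queries. Given a $k$-variant $J'$ and a list of $p$ of its edges, decide whether $J'$ is matchable, and if so compute the greedy matching $Q$. A query takes time $\tilde O((n+p)(1+k+|Q|)^{\omega-1})$ and is correct with high probability.*

*Proof.* Choose a random field element for every pair of vertices, and store $A=T^{-1}$. The matrix $T'$ of $J'$ differs from $T$ by a block $\Delta$ on $U\times U$. By the Woodbury identity, $T'$ is nonsingular exactly when $I+\Delta A[U,U]$ is, and its inverse is then
$$A'=A-A[\cdot,U]\,(I+\Delta A[U,U])^{-1}\Delta\,A[U,\cdot].$$

Let $Y=V(Q)$ at some point of the scan. The Schur complement
$$A'/Y=A'-A'[\cdot,Y]\,A'[Y,Y]^{-1}A'[Y,\cdot]$$
is the inverse of the matrix of $J'-Y$, padded with zero rows and columns. Hence the next edge $xy$ is accepted exactly when $(A'/Y)_{xy}\ne0$.

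Let $r$ be the current value of $1+k+|Q|$, and take the next $r$ edges of the list as a batch. The two formulas give the submatrix of $A'/Y$ on the ends of these edges in $O(r^\omega)$ operations. Process the first half of the batch recursively, take the Schur complement with respect to the newly accepted vertices, and process the second half recursively. The cost satisfies $c(r)=2c(r/2)+O(r^\omega)$, so $c(r)=O(r^\omega)$. This is $O(r^{\omega-1})$ per edge, except in the last batch, which costs $O(nr^{\omega-1})$.

The computation is correct if the determinants for $J$, and for the successive graphs $J'-V(Q)$ of the error-free scan, stay nonzero under the substitution. This holds with high probability. ∎

**Lemma 5.** *Let $J$ be a matchable $n$-vertex graph with edges coloured red and blue. It can be preprocessed in time $\tilde O(n^\omega)$ for the following queries. A query gives a set $U$ and a coloured graph $J'$, obtained by deleting some vertices of $U$ and inserting, deleting or recolouring edges inside $U$. The answer is either "not matchable" or the set $S$ of vertices covered by red edges in some perfect matching of $J'$. A query takes time $\tilde O(n(1+|U|+|S|)^{\omega-1})$ and is correct with high probability.*

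*Proof.* Replace each vertex $v$ by a path $v_b,v_0,v_r$. Replace a blue edge $uv$ by $u_bv_b$, and a red edge $uv$ by $u_rv_r$. Perfect matchings of the new graph correspond to those of $J$. The vertex $v$ is covered by a red edge exactly when $v_bv_0$ is used. Add $n$ spare isolated edges, and preprocess the result by Lemma 4.

If a query deletes an odd number of vertices, then $J'$ is not matchable. Otherwise, pair up the deleted vertices. For each pair $u,v$, replace a spare edge $ww'$ by $wu_b$ and $w'v_b$. This forces these two edges together with $u_0u_r$ and $v_0v_r$, and so simulates the deletion. The query thus becomes an $O(|U|)$-variant.

Compute the greedy matching for the list of all edges $v_bv_0$, and let $S$ be the set of accepted $v$. A perfect matching that contains the accepted edges contains no rejected edge of the list. So $S$ is as required. ∎

## 4. Discarding allowed edges

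We first show that a small random sample of a dense edge set closes an alternating walk with most of its edges. The proof starts with the standard decomposition into expanders.

**Lemma 6.** *Let $F$ be a set of $m$ edges on $n$ vertices, let $F'\subseteq F$ and $h>0$, and put $\lambda=\log_2(2n)$. Draw edges of $F$ independently and uniformly. Say that $uv\in F'$ is closed once $F'$ contains a walk*
$$u,a_1,b_1,\dots,a_j,b_j,v\qquad(j\ge1)$$
*in which the edges $a_ib_i$ come from different draws. For all but at most $8hn\lambda$ edges of $F'$, the expected number of draws until the edge is closed is at most $3\lambda m/h^2$.*

*Proof.* Orient $F'$ arbitrarily. View it as a bipartite graph on $2n$ vertices, with tails on the left and heads on the right.

Start with one part containing all the vertices. Split a part $P$ whenever it has a subset $W$ with $|W|\le|P|/2$ and fewer than $4h|W|$ edges to $P\setminus W$. Each vertex is on the smaller side at most $\lambda$ times, so at most $8hn\lambda$ edges are cut.

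Fix an uncut edge $uv$, with $u$ on the left, and work within its final part $P$. All degrees there are at least $4h$. Every set $W$ with $|W|\le2|P|/3$ has at least $2h|W|$ edges leaving it.

We grow a set $X$ of right vertices, starting from $\Gamma(u)$. Every $x\in X$ will be the end of a walk $u,a_1,b_1,\dots,a_i,b_i,x$, with $i\ge0$, whose edges $a_1b_1,\dots,a_ib_i$ come from different draws. Put
$$X^*=X\cup\{b\text{ on the left}:|\Gamma(b)\setminus X|<h\}.$$

Suppose $|X^*|\le2|P|/3$. At least $2h|X^*|$ edges leave $X^*$, and at most $h|X^*|$ of them leave from its left vertices. So at least $h|X|$ edges $ab$ have $a\in X$ and $b\notin X^*$. Wait until one is drawn, and add $\Gamma(b)$ to $X$. This adds at least $h$ vertices.

There are at most $n$ such steps, and $|X|\ge ih$ before the $i$th. Hence $|X^*|>2|P|/3$ after at most $(1+\ln n)m/h^2$ draws in expectation. Using fresh draws, grow a set $Y$ of left vertices from $\Gamma(v)$ in the same way, until $|Y^*|>2|P|/3$.

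Now $|X^*\cap Y^*|>|P|/3$. Each vertex of this intersection is incident to at least $3h$ edges between $X$ and $Y$. So there are at least $h|P|/2\ge2h^2$ such edges, and drawing any of them closes $uv$. The total expected number of draws is at most $(5/2+2\ln n)m/h^2\le3\lambda m/h^2$. ∎

**Proposition 7.** *Let $G,k,q$ be as in Theorem 2. In time $\tilde O(n^\omega)$ we can find, with high probability, a perfect matching $M$, a set $Z$ of $\tilde O(kq)$ vertices that is a union of $M$-edges, and a set $R\subseteq E(G-Z)\setminus M$ such that:*

*(a) all but $O(n^2/q)$ of the allowed edges of $G-Z$ lie in $R$;*

*(b) for every matchable $k$-variant $G'$ of $G$, the graph $G'\setminus R$ is matchable.*

*Proof.* We grow a matching $Q$, keeping $G-Z$ matchable for $Z=V(Q)$. An edge is *alive* if it is an allowed edge of $G-Z$. Adding an alive edge to $Q$ keeps $G-Z$ matchable and only shrinks the set of alive edges.

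A subset $Q'\subseteq Q$ *bypasses* an alive edge $uv$ if $G$ has a $Q'$-link from a neighbour of $u$ to a neighbour of $v$. We will *certify* edges that have many disjoint bypasses.

**The algorithm.** Let $F$ be the set of alive, uncertified edges, and let $m=|F|$. While $m>n^2/q$, perform a round with parameters
$$h=\frac{m}{800n\lambda},\qquad t=\left\lceil\frac{300\lambda m}{h^2}\right\rceil=O(q\lambda^3),\qquad g=100t+12(k+1).$$

1. Draw $g$ groups of $t$ edges, independently and uniformly from $F$. Scan the draws in order, adding an edge to $Q$ if it is alive at that moment. Let $Q_i$ consist of the edges added from group $i$.
2. Sample $\Theta(\log n)$ indices $i$ uniformly. Certify each edge of $F$ that is still alive and is bypassed by $Q_i$ for at least half of the samples.

At the end, extend $Q$ to a perfect matching $M$. Let $R$ consist of the alive, certified edges outside $M$.

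By the Chernoff bound, we may assume two things about step 2. Every certified edge is bypassed by at least $g/4\ge3k+3$ groups. Every surviving edge of $F$ that is bypassed by at least $3g/4$ groups is certified.

**A round takes time $\tilde O(n^\omega)$.** One inversion finds the alive edges. Step 1 is Lemma 4 with a list of $gt=\tilde O(kq)=\tilde O(n)$ edges.

For step 2, a $Q_i$-link from $a$ to $b$ exists exactly when $ab$ is an allowed pair of $G[V(Q_i)]$. So one inversion and two Boolean matrix products find all edges bypassed by a sampled $Q_i$.

**There are $O(\log n)$ rounds.** Let $F_i$ be the set of edges of $F$ that are alive just before group $i$, and let $F_{g+1}$ be the set alive after the last group. Call group $i$ *spoiled* if one of its draws belongs to $F_i$ but is no longer alive when scanned. Each draw is uniform given the earlier ones, and such an edge lies in $F_i\setminus F_{i+1}$. Hence
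$$\sum_{i=1}^g\Pr[i\text{ is spoiled}]\le\frac tm\,\mathbb E\sum_{i=1}^g|F_i\setminus F_{i+1}|\le t\le\frac g{100}.$$

Condition on the draws before group $i$, and apply Lemma 6 with $F'=F_i$. At most $m/100$ edges are exceptional. By Markov's inequality, each other edge of $F_i$ is closed by the $t$ draws of the group with probability at least $0.99$.

Suppose group $i$ is not spoiled and closes an edge $uv\in F_{g+1}$. All the draws $a_1b_1,\dots,a_jb_j$ on the closing walk were then added to $Q_i$. They are therefore disjoint from each other and from $u,v$. So $Q_i$ bypasses $uv$.

It follows that the expected number of pairs $(e,i)$, with $e\in F_{g+1}$ not bypassed by $Q_i$, is at most $0.03gm$. The expected number of edges for which more than $g/4$ groups fail is thus at most $0.12m$. With probability at least $3/4$ this number is at most $m/2$, and then the round halves $|F|$.

Since $F$ never grows, there are $O(\log n)$ rounds with high probability. This proves the bounds on the time and on $|Z|$. Part (a) follows from the stopping rule and $|M|\le n^2/q$.

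**Proof of (b).** Let $G'$ differ from $G$ only inside $U$, where $|U|\le k$. Delete the edges of $R$ from $G'$ one at a time. Suppose that the current graph $H$ is matchable, but that deleting $uv\in R$ destroys this property.

Then $J=H-u-v$ is matchable. Let $x\in\Gamma_H(u)$ and $y\in\Gamma_H(v)$ be distinct vertices of $J$. The pair $xy$ is forbidden in $J$. Otherwise a perfect matching of $J-x-y$, together with $ux$ and $vy$, would be a perfect matching of $H$ avoiding $uv$.

Let $N$ consist of the edges of $M$ disjoint from $U\cup\{u,v\}$. It is a matching of $J$ that misses at most $2k+2$ vertices.

The edge $uv$ has at least $3k+3$ bypassing links from different groups, and these are vertex-disjoint. At least $2k+3$ of them avoid $U$. Each edge of these links, and each edge attaching them to $u$ or $v$, has an end in $Z\setminus U$. Such an edge is neither in $R$ nor inside $U$, so it is present in $H$. We obtain $2k+3$ disjoint $N$-links in $J$ from $\Gamma_H(u)$ to $\Gamma_H(v)$, contradicting Lemma 3. ∎

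## 5. An ordering that near-perfect matchings rarely cross

For bipartite graphs, the next proposition follows from the Dulmage–Mendelsohn order. For general graphs we repeatedly apply the Gallai–Edmonds theorem (see [16] for both). As in other matching algorithms, for example [15], small and large blossoms are treated differently.

**Proposition 8.** *Let $J$ have at most $n$ vertices, and let $1\le q\le n$. Suppose we are given a perfect matching $M$ and the set of forbidden edges of $J$. In time $\tilde O(qn^2)$ we can partition $V(J)$ into blocks $V_1,\dots,V_p$, each a union of $M$-edges, and find sets $B_i\subseteq V_i$, such that:*

*(a) at most $n^2/q$ forbidden edges lie inside some $V_i$ but not inside $B_i$;*

*(b) if a matching $N$ of $J$ misses $d$ vertices, then for every $i$, at most $d+2q$ edges of $N$ leave $V_1\cup\dots\cup V_i$, and at most $d+2q$ lie inside $B_i$.*

*Proof.* In this proof, "forbidden" always refers to $J$. Put $D=n/q$. We maintain the set $W$ of vertices not yet placed in a block. It is always a union of $M$-edges, and initially $W=V(J)$.

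**One step.** Suppose some $v\in W$ is incident to at least $D$ forbidden edges inside $W$. Let
$$O=\{w\in W-v: J[W]-v-w\text{ is matchable}\}.$$
Call the components of $J[O]$ *blossoms*. Let $B$ be the set of neighbours of $O$ in $W\setminus O$; it contains $v$. The Gallai–Edmonds theorem for $J[W]-v$ gives the following facts.

- Each blossom is factor-critical, meaning that deleting any one vertex leaves it matchable.
- The blossoms can be indexed as $(K_b)_{b\in B}$ so that $M$ matches $b$ to a vertex of $K_b$, called its *base*. The rest of $K_b$ is matched by $M$ within $K_b$.

One unsuccessful Edmonds search from the mate of $v$ finds these sets. It scans only edges incident to $O$, so it takes time $\tilde O(n|O|)$.

A blossom is *large* if it has at least $D$ vertices, and *small* otherwise. Put $K'_b=K_b$ if $K_b$ is small, and let $K'_b$ consist of the base alone if $K_b$ is large. In both cases $K'_b$ is factor-critical.

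Form a digraph on $B$ with an arc $b\to c$ whenever $c\ne b$ has a neighbour in $K'_b$. List its strongly connected components so that no arc goes to a later component. For each component in this order, append a block $V_i$, where $B_i$ is the component and
$$V_i=B_i\cup\bigcup_{b\in B_i}K'_b .$$
Remove these blocks from $W$.

When no step is possible, append the remaining set $W$, if nonempty, as a final block with $B_i=\emptyset$.

**At most $q$ large blossoms occur in total.** For the analysis, maintain a partition of $V(J)$ into *cells*, such that each component of $J[W]$ lies in one cell. Initially there is one cell.

In a step, the cell of $v$ contains all the blossoms. It also contains the at least $D$ vertices $w\in W$ joined to $v$ by forbidden edges. No such $w$ lies in $O$, because a perfect matching of $J[W]-v-w$ would extend by $M$ to one of $J-v-w$.

Split off each large blossom as a new cell. All cells still have at least $D$ vertices. After $B$ is removed from $W$, each component of $J[W]$ again lies in one cell. There are never more than $n/D=q$ cells, which proves the claim.

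**Running time.** A step without large blossoms removes all of $O$ from $W$, so these steps take total time $\tilde O(n^2)$. At most $q$ other steps occur, and each takes time $\tilde O(n^2)$. Degree counters find the vertices $v$ in total time $O(n^2)$.

**Proof of (a).** Consider a block $V_i$ made in a step. An edge inside it lies inside $B_i$, lies inside a small blossom, or joins some $c\in B_i$ to some $K'_b$ with $b\in B_i$.

Edges of the last kind are allowed. If $c=b$, this follows from factor-criticality of $K'_b$. Otherwise the arc $b\to c$ lies on a directed cycle. For each vertex $a$ of the cycle, match its successor into $K'_a$, using the given edge when $a=b$. Complete the matching within each $K'_a$ by factor-criticality, and use $M$ elsewhere.

So every edge counted in (a) lies inside a small blossom or inside the final block. Each vertex is incident to fewer than $D$ of them.

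**Proof of (b).** For a vertex set $Y$, let $\psi(Y)$ be the number of vertices of $Y$ that $N$ does not match within $Y$. Thus $\psi(V(J))=d$.

Consider a step that starts with $W$ and has $j$ large blossoms. Let $P$ be the union of an initial segment of its blocks, and put $B'=B\cap P$. Let $d'\le\psi(W)$ be the number of vertices of $P$ that $N$ does not match within $W$.

The set $P$ contains at least $|B'|-j$ small blossoms. Each has odd size, and by the choice of order all its outside neighbours in $W$ lie in $B'$. So all but at most $d'$ of these blossoms send an $N$-edge to $B'$. Hence at most $d'+j$ vertices of $B'$ are not matched into these blossoms.

An $N$-edge from $P$ to $W\setminus P$ starts at one of those vertices or at the base of a large blossom. There are at most $d'+2j$ such edges. Therefore
$$\psi(W\setminus P)\le(\psi(W)-d')+(d'+2j)=\psi(W)+2j .$$
Also, at most $d'+j\le\psi(W)+j$ edges of $N$ lie inside $B'$.

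The values $j$ sum to at most $q$ over all steps. So $\psi(V_{i+1}\cup\dots\cup V_p)\le d+2q$ for every $i$, and $\psi(W)+j\le d+2q$ in every step. These inequalities give the two claims of (b). ∎

## 6. Proof of Theorem 2

**Preprocessing.** Compute $M,Z,R$ by Proposition 7. Find the forbidden edges of $J=G-Z$, and apply Proposition 8 to $J$ and the restriction of $M$.

Call an edge of $J\setminus R$ *local* if it lies inside some $V_i$ but not inside $B_i$. By Propositions 7(a) and 8(a), there are $O(n^2/q)$ local edges. Store a list of them.

Build a binary tree whose nodes are nonempty intervals of blocks, with all the blocks at the root. At a node with vertex set $W$, choose a *middle block* $V_i$ such that the part $W^-$ before it and the part $W^+$ after it each have at most $|W|/2$ vertices. The nonempty sets among $W^-$ and $W^+$ are the children. The tree has depth $O(\log n)$.

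At this node, colour an edge of $(J\setminus R)[W]$ blue if it is inside $W^-$, inside $W^+$, or a local edge of $V_i$. Colour the other edges red. A red edge crosses one of the two prefix cuts next to $V_i$, or lies inside $B_i$. This graph is matchable by $M$, and we preprocess it by Lemma 5.

Finally, build a *top structure* by applying Lemma 5 to $G\setminus R$, with an edge red exactly when it meets $Z$.

The nodes on one level of the tree are disjoint, so the total time is $\tilde O(n^\omega+qn^2)$.

**Query.** Let $G'$ differ from $G$ only inside $U$. Query the top structure with $G'\setminus R$, colouring an edge red if it meets $Z$ or is inside $U$. If this graph is not matchable, then neither is $G'$, by Proposition 7(b).

Otherwise we obtain a set $S_0\supseteq Z$ with $|S_0|\le2|Z|+k$. Let $H$ be $J\setminus R$ with the edges inside $U$ removed. Then $G'[S_0]$ and $H-S_0$ are both matchable.

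Call the following procedure at the root, with $S=S_0\setminus Z$. Its precondition is that $H[W]-S$ is matchable.

> **Solve**$(W,S)$. Query the structure of node $W$ with the graph $H[W]-S$, and let $S_W$ be the answer. For each child $W'$, call Solve$(W',(S\cup S_W)\cap W')$.

This query changes the stored graph only within $S\cup(U\cap W)$, as Lemma 5 requires. The red edges have a perfect matching on $S_W$, and the blue edges have one on $W\setminus(S\cup S_W)$. No blue edge joins two of the sets $W^-,V_i,W^+$. So the precondition holds for the children, and the local edges of $H$ have a perfect matching on $V_i\setminus(S\cup S_W)$.

Output the local edges of $H$, the edges of $G'[S_0]$, and the edges of every $G'[S_W]$.

**Correctness.** At every node, choose a red perfect matching on $S_W$ and a local perfect matching on $V_i\setminus(S\cup S_W)$. Their union $N$ is a perfect matching of $H-S_0$. Together with a perfect matching of $G'[S_0]$, it is a perfect matching of $G'$ contained in the output.

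**Running time.** The matching $N$ is a matching of $J$ that misses at most $|S_0|$ vertices. Apply Proposition 8(b) to it, and put $\beta=|S_0|+2q=\tilde O(kq)$.

At each node at most $3\beta$ red edges were chosen, so $|S_W|\le6\beta$. Each vertex of the argument $S$ belongs to $S_0$ or is matched by $N$ to a vertex outside $W$. Since $W$ is an interval of blocks, $|S|\le3\beta$.

By Lemma 5, the node takes time $\tilde O(|W|(kq)^{\omega-1})$. The whole tree and the top query therefore take time $\tilde O(n(kq)^{\omega-1})$.

The sets $S_0$ and $S_W$ are pairwise disjoint and have size $O(\beta)$. So listing the output takes time $O(n^2/q+n\beta)$, which is within the claimed bound. ∎

## 7. The dynamic algorithm

### 7.1 Reducing the number of vertices

The following lemma replaces $n$ by $O(\mu)$. It adapts the expansion lemma [22] and crown reductions [7] from kernelization.

**Lemma 9.** *Let $G$ be given by adjacency lists, let $C$ be a vertex cover, and suppose $|C|,k=O(s)$. In time $\tilde O(s^{2+o(1)})$ we can find a set $V_0\supseteq C$ with $|V_0|\le3|C|$, and a data structure for the following queries. Given a set $U$ with $|U|\le k$, find in time $\tilde O(k^3)$ a set $U'\supseteq U$ with $|U'|\le5|U|$ such that, whenever $G'$ differs from $G$ only inside $U$, the graph $G'[V_0]\cup G'[U']$ contains a maximum matching of $G'$.*

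*Proof.* Let $I=V(G)\setminus C$. For each $c\in C$, keep $2|C|+1$ of its edges to $I$, or all of them if there are fewer. Compute a maximum flow from $C$ to $I$ along these edges, with capacity two at each vertex of $C$ and one at each vertex of $I$. This takes time $s^{2+o(1)}$ [4].

An integral maximum flow and a minimum cut give a partition $C=C_1\cup C_2$ with two properties.

- The set $I_2$ of neighbours of $C_2$ in $I$ has size at most $2|C_2|$. In particular, no list of a vertex of $C_2$ was truncated.
- Each $c\in C_1$ has two neighbours $p_1(c),p_2(c)$ in $I_1=I\setminus I_2$, and all these vertices are distinct.

All neighbours of $I_1$ in $G$ lie in $C_1$. Put $V_0=C\cup I_2\cup p_1(C_1)$. For each $c\in C_1$, store $3k+1$ of its neighbours in $I_1$, or all of them if there are fewer.

**Query.** Let $L$ be the bipartite subgraph of $G$ between $C_1$ and $I_1\setminus U$. Start from the matching $N=\{cp_1(c):p_1(c)\notin U\}$, which misses at most $|U|$ vertices of $C_1$. Make $N$ maximum in $L$ by searching once from each of these vertices for an augmenting path.

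Let $Y$ be the set of vertices of $C_1$ reachable by alternating paths from those that remain exposed. All of $\Gamma_L(Y)$ is matched into $Y$, so
$$2|Y|-|U|\le|\Gamma_L(Y)|\le|Y|.$$
Thus $Y$ and $\Gamma_L(Y)$ each have at most $|U|$ vertices. Let $U'$ consist of $U$, $Y$, $\Gamma_L(Y)$, and the ends of the at most $|U|$ edges of $N$ that are not inside $V_0$.

**Correctness.** The vertices of $C_1\setminus Y$ are matched by $N$. All $G'$-neighbours of their partners lie in $C_1\setminus Y$. So in a maximum matching of $G'$ we may replace all edges meeting $C_1\setminus Y$ by the corresponding edges of $N$. These lie inside $V_0$ or inside $U'$.

Consider any other edge of the resulting matching that has an end $w\notin V_0$. Then $w\in I_1$. If the edge is not in $G$, it is inside $U$. Otherwise its other end is in $Y$, and $w\in U\cup\Gamma_L(Y)$. In both cases it is inside $U'$.

**Time.** At any moment, all but at most $2|U|$ vertices $c\in C_1$ have $p_2(c)$ exposed and outside $U$. A search can stop as soon as it discovers such a vertex $c$, or any exposed vertex of $I_1\setminus U$. It therefore scans $O(k)$ lists and reads at most $3k+1$ entries of each, so the stored lists suffice. There are $O(k)$ searches, including the one that finds $Y$. We undo the changes to $N$ after the query. ∎

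### 7.2 Reducing to perfect matchings

Let $K$ have an even number $\nu$ of vertices, and let $0\le j\le\nu/2$. Form $K^{(j)}$ by adding vertices $x_1,\dots,x_\nu,y_1,\dots,y_\nu$ and the following edges:

- all edges between $\{x_1,\dots,x_\nu\}$ and $V(K)$;
- the edges $x_iy_i$ for $i\le2j$;
- the edges $y_{2i-1}y_{2i}$ for $j<i\le\nu/2$.

Every $y_i$ has degree one. So a perfect matching matches exactly $\nu-2j$ of the $x_i$ into $V(K)$. The restrictions to $K$ of the perfect matchings of $K^{(j)}$ are therefore exactly the matchings of size $j$. Changing $j$ by one changes $K^{(j)}$ only inside a set of four vertices.

### 7.3 Proof of Theorem 1

Store the adjacency lists in persistent balanced search trees, so that earlier versions of the graph remain accessible. Let $M$ be the maintained matching.

To initialize $M$, apply Lemma 9 with $U=\emptyset$ and with $C$ the vertex set of a maximal matching. Then compute a maximum matching of $G[V_0]$. This takes time $\tilde O(n+m+\mu^\omega)$.

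**The structure for a snapshot.** Consider a snapshot $G$ with maximum matching $M_0$. Put $s=|M_0|+s_0$ for a sufficiently large constant $s_0$, and set
$$\kappa=\lceil s^{\omega-\gamma}\rceil,\qquad q=\lceil s^{2-\gamma}\rceil .$$
The structure will be valid for the next $3\kappa$ updates.

Apply Lemma 9 with $C=V(M_0)$ and $k=6\kappa$. Let $K$ be $G[V_0]$ padded with isolated vertices to $\nu$ vertices, where $\nu$ is a sufficiently large even multiple of $s$. The graph $K^{(|M_0|)}$ is matchable. Preprocess it by Theorem 2, with the above $q$ and with $k$ a sufficiently large multiple of $\kappa$.

The definition of $\gamma$ gives
$$\omega+2-2\gamma=\frac{\omega}{2\omega-1}<1,\qquad 1+(\omega-1)(\omega+2-2\gamma)=\gamma .$$
For $9/4\le\omega\le5/2$ we also have $4-\gamma\le\omega$ and $3(\omega-\gamma)\le\gamma$. Hence the hypotheses of Theorem 2 hold and the construction takes time $\tilde O(s^\omega)$. A query to Lemma 9 or Theorem 2 takes time $\tilde O(s^\gamma)$.

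**An update.** Let $G'$ be the graph after the update. If the update deleted an edge of $M$, remove it from $M$. Now $M$ is at most one edge short of maximum. Put $j=|M|+1$.

Let $U$ consist of the ends of all edges updated since the snapshot, and obtain $U'$ from Lemma 9. Identify the vertices of $U'\setminus V_0$ with padding vertices of $K$. Then $G'[V_0]\cup G'[U']$ becomes an $O(\kappa)$-variant $K'$ of $K$, with the same matching number as $G'$.

Since $j$ differs from $|M_0|$ by $O(\kappa)$, the graph $(K')^{(j)}$ is an $O(\kappa)$-variant of $K^{(|M_0|)}$. Query it using Theorem 2.

If it is not matchable, then $M$ is maximum. Otherwise we obtain $\tilde O(s^\gamma)$ edges of $G'$ that contain a matching of size $|M|+1$. Their union with $M$ contains an $M$-augmenting path. Find one in time $\tilde O(s^\gamma)$ and augment.

**Worst-case time.** Divide the updates into epochs. Take a snapshot at the start of each epoch, and let the epoch last for that snapshot's $\kappa$ updates. Spread the construction of its structure evenly over the epoch, and use the structure during the following epoch. The first epoch uses a structure built during preprocessing.

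For $s_0$ large enough we have $\kappa\le s/8$, and the following epoch has length at most $2\kappa$. So the structure is used within $3\kappa$ updates of its snapshot, and $\mu+s_0=\Theta(s)$ throughout. The construction costs $\tilde O(s^\omega/\kappa)=\tilde O(s^\gamma)$ per update. Any computation that exceeds its time bound is stopped and counted as a failure.

**Adaptive adversaries.** Each snapshot is processed with fresh randomness. With high probability the conclusions of Propositions 7 and 8 hold for it, and they then hold for all queries at once.

The only other randomness that affects a query is the substitution in Lemma 4, which we choose independently for each structure. Compare the algorithm with an ideal version that computes every greedy matching in a query without error. The interaction between the adversary and the ideal version is independent of these substitutions. By a union bound, with high probability the real structures answer every query of that interaction correctly. In that event the real and ideal interactions coincide. ∎

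## 8. Two consequences

**Corollary 10.** *The following objects can be maintained explicitly under edge insertions and deletions, with the same probabilistic guarantees as in Theorem 1.*

*(a) A maximum family of internally vertex-disjoint $s$–$t$ paths in a digraph, in worst-case time $\tilde O(n^\gamma)$.*

*(b) A maximum-weight matching in a bipartite graph with polynomially bounded positive integer weights, in worst-case time $\tilde O(w\Lambda^\gamma)$. Here $w$ is the weight of the updated edge, and $\Lambda$ is the larger of the optimal weights before and after the update.*

*Proof.* (a) For each $v\ne s,t$, create vertices $v^-,v^+,s_v,t_v$ and the edge $v^-v^+$. Represent arcs $uv$, $sv$ and $vt$ by edges $u^+v^-$, $s_vv^-$ and $v^+t_v$, respectively. Treat an arc $st$ separately. Disjoint augmenting paths for the matching $\{v^-v^+\}$ correspond to internally disjoint $s$–$t$ paths. The symmetric difference with a maximum matching contains a largest such family.

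(b) Replace each edge $uv$ of weight $w$ by the $w$ unweighted edges $u_iv_{w+1-i}$, for $1\le i\le w$. Kao, Lam, Sung and Ting [13] proved that the matching number of the resulting graph equals the maximum weight of a matching in the original graph. Maintain a maximum matching of the unweighted graph by Theorem 1.

At most $\Lambda$ original edges have a copy in this matching. By the same theorem of [13], applied to the subgraph they form, they contain a matching of optimal weight. Extract it by minimum-cost flow [4], in time almost linear in $\Lambda$. ∎
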